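\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}\setlist[enumerate]{nosep,label=\textnormal{(\arabic*)}}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\bt}{b^{(2)}_2}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

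\title[Coherence of integral group rings]{On the coherence of integral group rings of one-relator, free-by-polycyclic and $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral group ring $\Z[G]$ is coherent if $G$ is a one-relator group, a virtually free-by-polycyclic group, or the fundamental group of a $3$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented, and a ring is \emph{coherent} if its finitely generated left ideals are. Coherence of $\Z[G]$ is a strong finiteness property, with the following consequences:
\begin{enumerate}
\item every finitely generated subgroup of $G$ is of type $\mathrm{FP}_\infty$;
\item if $\cd(G)<\infty$, then Waldhausen's Nil groups vanish for every splitting with edge group $G$, so that such splittings give exact Mayer--Vietoris sequences in algebraic $K$-theory \cite{Wal}.
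\end{enumerate}
Three of the main coherence theorems for groups concern $3$-manifold groups \cite{Sco}, free-by-cyclic groups \cite{FH} and one-relator groups \cite{JL}.

Much less is known about the corresponding rings. The classical results cover graphs of groups whose edge groups have Noetherian group rings \cite{Wal,Abe}. More recent ones come from the vanishing of the second $L^2$-Betti number, and require the coefficients to be a field $k$. Jaikin-Zapirain and Linton showed that $k[G]$ is coherent if $G$ is a one-relator group and $k$ has characteristic zero, or if $G$ is free-by-cyclic \cite{JL} (see also \cite{HL}). Fisher and S\'anchez-Peralta showed that a finitely generated residually poly-$\Z$ group with $\cd_\Q(G)\leqslant2$ and $\bt(G)=0$ is free-by-\{poly-$\Z$\}, and deduced that $k[G]$ is coherent \cite[Corollaries 1.2 and 4.6]{FS}.

These arguments take place in global dimension two, where the kernel of a map of free modules is projective and can be measured by a single rank. This mechanism is lost over $\Z$, and for closed aspherical $3$-manifolds it is lost over every coefficient ring. The aim of this article is to remove both restrictions, which gives the integral counterparts of all three theorems above.

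\begin{thm}\label{thm:main}
The ring $\Z[G]$ is coherent in each of the following cases:
\begin{enumerate}
\item $G$ is a one-relator group;
\item $G$ is virtually free-by-polycyclic;
\item $G$ is the fundamental group of a $3$-manifold.
\end{enumerate}
\end{thm}

In (2), the free kernel may have infinite rank and $G$ may have any cohomological dimension. Combining this case with \cite{FS} and with the work of Fisher, Linton and S\'anchez-Peralta on RFRS groups \cite{FLS} gives the following.

\begin{cor}\label{cor:dim2}
Let $G$ be a finitely generated group with $\cd_\Q(G)\leqslant2$.
\begin{enumerate}
\item If $G$ is residually poly-$\Z$ and $\bt(G)=0$, then $\Z[G]$ is coherent.
\item If $G$ is virtually RFRS, then $\Z[G]$ is coherent if and only if $G$ is coherent, if and only if $\bt(G)=0$.
\end{enumerate}
\end{cor}

The difficulty in passing from fields to $\Z$ is that finitely presented modules can have unbounded torsion. For example, if $F$ is free on $a$ and $b$, then $a^n-b^n$ has order $2^n$ in the quotient of $\Z[F]$ by the left ideal generated by $2a-1$ and $2b-1$. We control denominators by proving a Gauss lemma in the Hughes-free division ring of $\Q[G]$ (Section~\ref{sec:gauss}). This suffices for torsion-free one-relator groups. For (2), we use the Gauss lemma to show that the derived category of $\Z[F]$ contains a locally Noetherian heart, although $\Z[F]$ is far from Noetherian (Section~\ref{sec:heart}). Hilbert's basis theorem then carries this heart through a poly-$\Z$ extension. Case (3) follows from (2) and virtual fibring.

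Several ingredients are adapted from elsewhere. The use of coproducts of division rings goes back to Lewin and Lewin \cite{LL}; see \cite{FS2,FGS} for recent developments. Tilting is due to Happel, Reiten and Smal\o\ \cite{HRS}, and Hilbert's theorem was applied to hearts by Abramovich and Polishchuk \cite{AP}. Lemma~\ref{lem:lattice} is modelled on King's stability for quivers \cite{Kin} and Langton's modification of lattices \cite{Lan}.

We do not know the answer to the following question, even over a field.

\begin{q}
Let $G$ be residually poly-$\Z$ with $\cd_\Q(G)\leqslant2$. If $\Z[G]$ is coherent, must $\bt(G)$ vanish?
\end{q}

\section{Preliminaries}

Modules are left modules unless stated otherwise, and matrices act on the right of row vectors. We write ${}_nM$ for the submodule of $M$ killed by an integer $n$.

A module is \emph{coherent} if it is finitely generated and its finitely generated submodules are finitely presented. Coherent modules are closed under kernels, cokernels and extensions. A ring is coherent if and only if every map between finitely generated free modules has finitely generated kernel. Since $\Z[G]$ is free over the group rings of subgroups, coherence of $\Z[G]$ passes to finite-index overgroups and to directed unions.

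\begin{thm}[\cite{Wal,Abe}]\label{thm:graph}
Let $G$ be the fundamental group of a finite graph of groups. If the integral group rings of the vertex groups are coherent and those of the edge groups are Noetherian, then $\Z[G]$ is coherent.
\end{thm}

Let $G$ act on a field $E$, and let $E\rtimes G$ be the skew group ring. Suppose that $E\rtimes G$ is a subring of a division ring $\cD$ and generates it as a division ring. For $A\leqslant G$, let $\cD_A$ be the division closure of $E\rtimes A$.

\begin{defn}
We call $\cD$ a \emph{Linnell ring} for $E\rtimes G$ if, for every $A\leqslant G$, elements of $G$ in distinct cosets $Ag$ are left linearly independent over $\cD_A$.
\end{defn}

This condition passes to the division closure of $E'\rtimes A$, for any subgroup $A$ and any $A$-invariant subfield $E'\subseteq E$. Recall that locally indicable groups admit right-invariant Conradian orders. Given such an order, let $E((G))$ be the right $E\rtimes G$-module of formal sums $\sum e_gg$ with well-ordered support.

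\begin{thm}[Hughes \cite{Hug}, Gr\"ater {\cite[Section 8]{Gra}}]\label{thm:HG}
Let $G$ be locally indicable. Linnell rings for $E\rtimes G$ are the same as Hughes-free division rings. If one exists, then it is unique up to isomorphism over $E\rtimes G$, and $E((G))$ is a right module over it.
\end{thm}

We denote the Linnell ring of a group algebra by $\cD_{k[G]}$. Torsion-free one-relator groups are locally indicable \cite{Bro,How}.

The \emph{universal localisation} $\Sigma^{-1}R$ is obtained from $R$ by universally inverting a set $\Sigma$ of square matrices. We use the following facts from \cite{Coh,Sch}.
\begin{enumerate}
\item An iterated universal localisation is a universal localisation. If $S$ is a universal localisation of $R$, then $\Tor_1^R(S,S)=0$.
\item Let $R\to\cD$ be a map to a division ring, and let $\Sigma$ consist of all matrices that become invertible over $\cD$. Then $\Sigma^{-1}R$ is local, with maximal ideal the kernel of $\Sigma^{-1}R\to\cD$. Every element of the division closure of the image of $R$ is an entry of the inverse of a matrix in $\Sigma$.
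\item A \emph{fir} is a ring whose one-sided ideals are free of unique rank. A fir embeds in its universal field of fractions, which is a universal localisation. Submodules of a free module over a fir are free, and those of any bounded rank satisfy the ascending chain condition.
\end{enumerate}
If $F$ is free, then $k[F]$ is a fir and its universal field of fractions is $\cD_{k[F]}$ \cite{Lew}. Ranks of linear matrices over this division ring are computed as follows.

\begin{thm}[\cite{FR,IQS}]\label{thm:rank}
Let $B_1,\dots,B_s\colon U\to V$ be linear maps of finite-dimensional $k$-spaces, with span $\cB$, and let $F$ be free on $y_1,\dots,y_s$. The rank of $\sum y_iB_i$ over $\cD_{k[F]}$ is
\[
r=\min_{U'\leqslant U}\bigl(\dim U/U'+\dim\cB U'\bigr).
\]
If $k$ is infinite, then for some $t\geqslant1$ there are $Y_i\in\mathrm M_t(k)$ such that $\sum Y_i\otimes B_i$ has rank $tr$.
\end{thm}

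\section{The Gauss subring}\label{sec:gauss}

We first construct Linnell rings for one-relator groups in every characteristic. For a group $G$ and a field $k$, let $\Omega=\bigsqcup_{A\leqslant G}G/A$, and let $k(\Omega)$ be the field of rational functions in variables $x_\omega$, $\omega\in\Omega$, permuted by $G$. With these coefficients the Linnell condition is automatic.

\begin{lem}\label{lem:artin}
Let $H\leqslant G$. Every division ring that contains $k(\Omega)\rtimes H$ and is generated by it is a Linnell ring.
\end{lem}
\begin{proof}
We follow Artin's proof of the independence of characters. Let $A\leqslant H$, and suppose that $\sum_{i=1}^nd_ig_ie_i=0$, where $0\neq d_i\in\cD_A$, $0\neq e_i\in k(\Omega)$, and the cosets $Ag_i$ are distinct. Take $n\geqslant1$ minimal; clearly $n\geqslant2$. The variable $x$ indexed by the trivial coset in $G/A$ commutes with $k(\Omega)\rtimes A$, hence with $\cD_A$. The variables $x_i=g_i^{-1}xg_i$ are pairwise distinct. Multiplying the relation by $x$ on the left and by $x_1$ on the right, and subtracting, gives the shorter relation $\sum_{i\geqslant2}d_ig_ie_i(x_i-x_1)=0$.
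\end{proof}

\begin{prop}\label{prop:good}
Let $G$ be a finitely generated torsion-free one-relator group and let $k$ be a field. Then $k(\Omega)\rtimes G$ has a Linnell ring, which is a universal localisation of it. In particular, $\cD_{k[G]}$ exists.
\end{prop}
\begin{proof}
Write $R_H=k(\Omega)\rtimes H$. Call $H\leqslant G$ \emph{good} if $R_H$ embeds in a division ring $\cD_H$ that is a universal localisation of $R_H$. By Lemma~\ref{lem:artin} and Theorem~\ref{thm:HG}, $\cD_H$ is then the unique Linnell ring of $R_H$. The trivial group is good, as are conjugates of good subgroups. By uniqueness, directed unions of good subgroups are good.

Suppose that $H=N\rtimes\langle t\rangle$, with $N$ good and $t$ of infinite order. By uniqueness, conjugation by $t$ extends to $\cD_N$. The resulting skew Laurent polynomial ring over $\cD_N$ is a universal localisation of $R_H$, contains $R_H$, and is an Ore domain. Hence $H$ is good.

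Suppose that $H=H_1*_AH_2$, with $H_1$ and $H_2$ good. The division closures of $R_A$ in $\cD_{H_1}$ and $\cD_{H_2}$ are isomorphic over $R_A$, so we may form the coproduct $C=\cD_{H_1}*_{\cD_A}\cD_{H_2}$. As $R_A\to\cD_A$ is an epimorphism of rings, $C$ is a universal localisation of $R_H=R_{H_1}*_{R_A}R_{H_2}$. By Cohn's theorem on coproducts of division rings \cite[Section 5.3]{Coh2}, $C$ is a fir, and if $\{1\}\sqcup T_i$ is a left $\cD_A$-basis of $\cD_{H_i}$, then the alternating words in $T_1$ and $T_2$ form a left $\cD_A$-basis of $C$. The Linnell condition lets us choose $\{1\}\sqcup T_i$ to contain a transversal for $A$ in $H_i$. Thus $R_H$ embeds in $C$, and the universal field of fractions of $C$ shows that $H$ is good.

By the form of the Magnus--Moldavanskii hierarchy in \cite[Theorem 1.1]{Lin}, there is a chain $G=G_0\geqslant\dots\geqslant G_n=\{1\}$ in which $G_i$ is an HNN extension of $G_{i+1}$. The kernel of the associated map $G_i\to\Z$ is a directed union of iterated amalgams of conjugates of $G_{i+1}$. So every $G_i$ is good.
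\end{proof}

The next lemma lifts these division rings to characteristic zero.

\begin{lem}\label{lem:lift}
Let a locally indicable group $G$ act on a commutative discrete valuation ring $W$ with uniformiser a prime number $p$. Suppose that $(W/p)\rtimes G$ has a Linnell ring $\overline\cD$ that is a universal localisation. Let $\Sigma$ be the set of matrices over $W\rtimes G$ that are invertible over $\overline\cD$. Then $W[1/p]\rtimes G$ has a Linnell ring $\cD$, over which all members of $\Sigma$ are invertible. The image $\cO_p$ of $\Sigma^{-1}(W\rtimes G)$ in $\cD$ satisfies $\cO_p/p\cO_p=\overline\cD$, and every non-zero element of $\cD$ has the form $p^ju$ with $j\in\Z$ and $u\in\cO_p^\times$.
\end{lem}
\begin{proof}
Fix a right-invariant Conradian order on $G$. Let $V_j$ be the right $W\rtimes G$-module of formal sums with coefficients in $W/p^j$ and well-ordered support, and put $V=\varprojlim V_j$. Then $V$ has no $p$-torsion, $\bigcap_jp^jV=0$, and $V\neq pV$. By Theorem~\ref{thm:HG}, an $n\times n$ matrix in $\Sigma$ acts bijectively on $V_1^n$. The exact sequences $0\to V_j\to V_{j+1}\to V_1\to0$ show that it acts bijectively on each $V_j^n$, and so on $V^n$. Therefore $V$ is a module over $L=\Sigma^{-1}(W\rtimes G)$. Let $\cO_p$ be the ring of operators by which $L$ acts.

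By hypothesis $L/pL=\overline\cD$, so $L$ is local with maximal ideal $pL$. In $\cO_p$, the element $p$ is neither a unit nor a zero divisor, and $\bigcap_jp^j\cO_p=0$. Hence $\cO_p/p\cO_p=\overline\cD$, and every non-zero element of $\cO_p$ is a power of $p$ times a unit. So $\cD=\cO_p[1/p]$ is a division ring acting on $V[1/p]$. It contains $W[1/p]\rtimes G$, as one sees by acting on the series $1$, and it is generated by this ring.

It remains to check the Linnell condition, for which we use the argument of \cite[Section 2.3]{JL}. Let $A\leqslant G$. The projection of $V[1/p]$ onto the series supported on $A$ commutes with $W[1/p]\rtimes A$, hence with $\cD_A$. Thus $1\cdot dg$ is supported on $Ag$ for all $d\in\cD_A$. If $\sum d_ig_i=0$ with the cosets $Ag_i$ distinct, then $1\cdot d_i=0$ for each $i$, and so $d_i=0$.
\end{proof}

\begin{prop}\label{prop:gauss}
Let $G$ be a free group or a finitely generated torsion-free one-relator group. There is a subring $\cO$ of $\cD_{\Q[G]}$ such that
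\begin{enumerate}
\item $\cO\cap\Q[G]=\Z[G]$;
\item every non-zero element of $\cD_{\Q[G]}$ is a rational multiple of a unit of $\cO$;
\item if $G$ is free, then $\cO/p\cO=\cD_{\F_p[G]}$ for all primes $p$, and every automorphism of $G$ extends to $\cO$.
\end{enumerate}
\end{prop}
\begin{proof}
For each prime $p$ apply Lemma~\ref{lem:lift}. If $G$ is free, take $W=\Z_{(p)}$. Otherwise take $W=\Z[x_\omega:\omega\in\Omega]_{(p)}$, as Proposition~\ref{prop:good} allows. In either case the division closure of $\Q[G]$ in $\cD$ is $\cD_{\Q[G]}$. Let $\cO$ consist of the elements of $\cD_{\Q[G]}$ that lie in $\cO_p$ for all $p$. Since $\F_p[G]$ embeds in $\cO_p/p\cO_p$, we get (1).

We claim that a matrix $A$ over $\Z[G]$ that is invertible over $\cD_{\Q[G]}$ is invertible over $\cD_{\F_p[G]}$ for all but finitely many $p$. If not, take a non-principal ultraproduct of the rings $\cD_{\F_p[G]}$ over the exceptional primes. This is a division ring containing $\Q[G]$, over which $A$ is singular. The Linnell condition passes to the division closure of $\Q[G]$ in the ultraproduct, so this closure is $\cD_{\Q[G]}$, a contradiction.

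It follows that each element of $\cD_{\Q[G]}$ lies in almost all $\cO_p$. So if $d\neq0$ and we write $d=p^{j_p}u_p$ with $u_p\in\cO_p^\times$, then almost all $j_p$ vanish, and $d/\prod_pp^{j_p}$ is a unit of $\cO$. This proves (2).

Let $G$ be free, so that $\cO_p\subseteq\cD_{\Q[G]}$. Every element of $\cO_p$ is moved into $\cO$ by an integer prime to $p$, whence $\cO/p\cO=\cO_p/p\cO_p$. By uniqueness, an automorphism of $G$ extends to $\cD_{\Q[G]}$ and to $\cD_{\F_p[G]}$. It thus preserves $\Sigma$, and therefore $\cO_p$.
\end{proof}

By (1) and (2), every one-sided ideal of $\cO$ is generated by an integer. In particular, $\cO$ is Noetherian.

\begin{thm}\label{thm:onerel}
If $G$ is a free group or a finitely generated torsion-free one-relator group, then $\Z[G]$ is coherent.
\end{thm}
\begin{proof}
We begin with the argument of \cite{JL} over a prime field $k$. Put $\cD=\cD_{k[G]}$, and let $K$ be the kernel of a map $f\colon k[G]^m\to k[G]^n$. As $\cd(G)\leqslant2$, the module $K$ is projective. The right $k[G]$-module $\cD$ has weak dimension at most one. This is clear for free groups, and for one-relator groups it holds whenever $\cD$ exists \cite[Theorem 1.7]{JL}. So $\Tor_1(\cD,\im f)=\Tor_2(\cD,\coker f)=0$, and
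\begin{equation}\label{eq:inj}
\cD\otimes_{k[G]}K\longrightarrow\cD^m\quad\text{is injective.}
\end{equation}
Realise $K$ as a summand of a free module. Some finite subset of $K$ spans $\cD\otimes K$, and it involves only finitely many coordinates. The other coordinates vanish on $\cD\otimes K$, hence on $K$. So $K$ is finitely generated, and $k[G]$ is coherent.

Now put $\Lambda=\Z[G]$ and $\cD=\cD_{\Q[G]}$. By the above, $\Lambda/p\Lambda$ is a coherent $\Lambda$-module for each prime $p$. Taking extensions, so is $\Lambda/N\Lambda$ for each $N\geqslant1$.

Let $K$ be the kernel of a map $\Lambda^m\to\Lambda^n$. Since $K\otimes\Q$ is finitely generated and projective, there is a matrix $A\colon\Lambda^r\to K$ such that $A\otimes\Q$ has a section $s\colon K\otimes\Q\to\Q[G]^r$. By \eqref{eq:inj}, $s$ is the restriction of a $\cD$-linear map $\cD^m\to\cD^r$, with matrix $B$ say. Choose $N\geqslant1$ such that $NB$ has entries in $\cO$. For $x\in K$ we have
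\[
Ns(x)=xNB\in\Q[G]^r\cap\cO^r=\Lambda^r,
\]
and so $NK\subseteq\im A$. Therefore $v\mapsto vA/N$ induces a surjection onto $K/\im A$ from the kernel of $A\colon(\Lambda/N\Lambda)^r\to(\Lambda/N\Lambda)^m$. This kernel is finitely generated, and hence so is $K$.
\end{proof}

\section{A Noetherian heart for free groups}\label{sec:heart}

In this section $F$ is a free group with basis $X$, of any cardinality, $\Lambda=\Z[F]$, and $\cO$ is the ring from Proposition~\ref{prop:gauss}. We write $\cD_k$ for $\cD_{k[F]}$. For a $\Lambda$-module $M$, put $\tau(M)=\Tor_1^\Lambda(\cO,M)$. Since $\cO$ is flat over $\Z$, the standard flat resolution of length one identifies $\tau(M)$ with the kernel of
\begin{equation}\label{eq:tau}
\partial\colon\bigoplus_{x\in X}\cO\otimes_\Z M\longrightarrow\cO\otimes_\Z M,\qquad(a\otimes m)_x\longmapsto ax\otimes m-a\otimes xm,
\end{equation}
and shows that the higher Tor groups vanish. Thus $\tau$ is left exact and commutes with direct limits. If $M$ is a module over $k[F]$, with $k$ a prime field, then $\tau(M)=\Tor_1^{k[F]}(\cD_k,M)$.

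\begin{defn}
A $\Lambda$-module $M$ is \emph{positive} if $\tau(M)=0$. It is \emph{negative} if it has no non-zero map to a positive module, and \emph{acyclic} if it is positive and $\cO\otimes_\Lambda M=0$.
\end{defn}

These classes are invariant under automorphisms of $F$. Free modules are positive. So are the $\cD_k$, being universal localisations, and so is $\cO\subseteq\cD_\Q$. Finitely generated $\cO$-modules are iterated extensions of $\cO$ and the $\cD_{\F_p}$, so all $\cO$-modules are positive. In particular, $\cO\otimes_\Lambda T=0$ whenever $T$ is negative.

\begin{lem}\label{lem:lattice}
Every module $M$ that is not positive contains a non-zero finitely generated negative submodule.
\end{lem}
\begin{proof}
A \emph{diagram} $L$ consists of finitely generated abelian groups $L_0$ and $L_x$ for $x\in X$, almost all zero, and maps $\alpha_x,\beta_x\colon L_x\to L_0$. It is a diagram \emph{in} a $\Lambda$-module if $L_x\leqslant L_0$ are subgroups of that module, $\alpha_x$ is the inclusion, and $\beta_x$ is multiplication by $x$. Diagrams of finite-dimensional vector spaces are defined in the same way. For these we put $\theta(W)=\dim W_0-\sum_x\dim W_x$, which is additive in exact sequences.

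If $L$ is a diagram in a positive module, then \eqref{eq:tau} restricts to an injection $\bigoplus_x\cO\otimes L_x\to\cO\otimes L_0$. Comparing ranks, and multiplicities of composition factors, we obtain
\begin{equation}\label{eq:ineq}
\theta(L\otimes\Q)\geqslant0,\qquad\text{and}\qquad\prod_x|L_x|\leqslant|L_0|\ \text{ if $L_0$ is finite.}
\end{equation}
For a diagram $L$ in $M$, a map from $\Lambda L_0$ to a positive module sends $L$ onto a quotient diagram satisfying \eqref{eq:ineq}. It is therefore enough to find a non-zero $L$ in $M$ with no non-zero quotient satisfying \eqref{eq:ineq}.

\begin{claim}\label{claim:field}
Let $k$ be a prime field. A $k[F]$-module that is not positive contains a non-zero $k$-linear diagram $W$ all of whose non-zero quotients have $\theta<0$.
\end{claim}
\begin{proof}
A non-zero element of $\ker\partial$ is supported on some diagram $W$, so the matrix with blocks $x\alpha_x-\beta_x$ is not injective over $\cD_k$. Multiply the $x$-block by a new free generator $y_x$. The elements $y_xx$ and $y_x$ form a basis of the larger free group, so Theorem~\ref{thm:rank} applies to the maps $\alpha_x,\beta_x\colon\bigoplus_xW_x\to W_0$. It gives a subspace $U'$ with $\dim\cB U'<\dim U'$. The projections of $U'$ to the $W_x$, together with $\cB U'$, form a subdiagram with $\theta<0$. Replace $W$ by a minimal subdiagram with $\theta<0$. Its proper subdiagrams have $\theta\geqslant0$, so its non-zero quotients have $\theta<0$. \renewcommand\qedsymbol{$\diamond$}
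\end{proof}

If ${}_pM$ is not positive for some prime $p$, the claim finishes the proof. Otherwise $\tau(M)$ is torsion-free, since ${}_p\tau(M)=\tau({}_pM)$, and so $M\otimes\Q$ is not positive. Let $W$ be a diagram in $M\otimes\Q$ as in the claim. Clearing denominators gives a diagram $L$ in $M$ with $L\otimes\Q=W$.

\begin{claim}\label{claim:bound}
The finite quotients $\overline L$ of $L$ with $\prod_x|\overline L_x|\leqslant|\overline L_0|$ have bounded order.
\end{claim}
\begin{proof}
Let $d=\dim W_0\geqslant1$. Put $U=\bigoplus_xW_x^d$ and $V=W_0^{d+1}$, and let $\cB$ be spanned by the maps $Y\otimes\alpha_x$ and $Y\otimes\beta_x$, where $Y$ ranges over $(d+1)\times d$ matrices. Given $U'\leqslant U$, let $W'$ be the subdiagram generated by the components of the elements of $U'$, and let $\overline W=W/W'$. Then $U'\leqslant\bigoplus_x(W'_x)^d$ and $\cB U'=(W'_0)^{d+1}$. Either $\overline W=0$ or $\sum_x\dim\overline W_x\geqslant\dim\overline W_0+1$, and in both cases $d\sum_x\dim\overline W_x\geqslant(d+1)\dim\overline W_0$. Hence $\dim U/U'+\dim\cB U'\geqslant\dim V$.

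By Theorem~\ref{thm:rank}, there are $t\geqslant1$ and integer matrices $Y_x,Z_x$ such that
\[
\sum_x(Y_x\otimes\alpha_x+Z_x\otimes\beta_x)\colon\bigoplus_xL_x^{td}\longrightarrow L_0^{t(d+1)}
\]
has finite cokernel, of order $c$ say. The induced map for $\overline L$ has cokernel of order at most $c$. Thus $|\overline L_0|^{t(d+1)}\leqslant c\prod_x|\overline L_x|^{td}\leqslant c|\overline L_0|^{td}$, and $|\overline L_0|\leqslant c$. \renewcommand\qedsymbol{$\diamond$}
\end{proof}

Choose a quotient as in Claim~\ref{claim:bound} with $|\overline L_0|\prod_x|\overline L_x|$ maximal, and let $L'$ be its kernel. Then $L'\otimes\Q=W$. If a quotient $L'/L''$ satisfies \eqref{eq:ineq}, then it is finite by the choice of $W$. Since orders multiply in extensions, $L/L''$ is again a quotient as in Claim~\ref{claim:bound}, so $L''=L'$ by maximality. Thus $L'$ is the required diagram.
\end{proof}

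By Lemma~\ref{lem:lattice}, a module is positive exactly when it receives no non-zero map from a negative module. In other words, the negative and the positive modules form a torsion pair.

\begin{lem}\label{lem:restrict}
The largest negative submodule of a finitely presented module $M$ is finitely generated.
\end{lem}
\begin{proof}
As $\Lambda$ is coherent (Theorem~\ref{thm:onerel}) and $\cO$ is Noetherian, $\tau(M)$ is a Noetherian $\cO$-module. Choose a finitely generated negative $T\leqslant M$ with $\tau(T)\leqslant\tau(M)$ maximal. If $M/T$ were not positive, it would contain a non-zero finitely generated negative submodule $T'/T$. Then $T'$ is negative, and the exact sequence
\[
0\to\tau(T)\to\tau(T')\to\tau(T'/T)\to\cO\otimes_\Lambda T=0
\]
contradicts maximality, because $\tau(T'/T)\neq0$.
\end{proof}

\begin{lem}\label{lem:acc}
In a finitely presented module $M$, every chain $S_1\leqslant S_2\leqslant\cdots$ of finitely generated acyclic submodules stabilises.
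\end{lem}
\begin{proof}
First let $M=k[F]^m/L$, with $k$ a prime field. The preimages of the $S_i$ in $k[F]^m$ are free, and by acyclicity they have the same finite rank as $L$. They stabilise because $k[F]$ is a fir.

In general, quotients of acyclic modules by acyclic submodules are acyclic. Applying the first case to $M\otimes\Q$ and factoring out a term of the chain, we may assume that each $S_i$ is a torsion abelian group. Write $M=\Lambda^m/L$, so that $S_i\leqslant(L\otimes\Q)/L$. Since $L\otimes\Q$ is free of some finite rank $r$, there are a free $\Lambda$-module $P$ and an integer $N\geqslant1$ with $NP\leqslant L\leqslant P\leqslant L\otimes\Q$. By Proposition~\ref{prop:gauss}(1), $(L\otimes\Q)/P$ embeds in the $\cO$-module $(\cD_\Q/\cO)^r$. As $\cO\otimes_\Lambda S_i=0$, the image of $S_i$ in this module is zero. Hence $NS_i=0$ for all $i$.

We finish by induction on $N$. Let $p$ be a prime dividing $N$. The module $pS_i$ is both a submodule and a quotient of $S_i$, so it is acyclic. Therefore ${}_pS_i$ is acyclic too. By coherence, the ${}_pS_i$ and ${}_pM$ are finitely presented $\F_p[F]$-modules, so the ${}_pS_i$ stabilise at some $S$. For large $i$, the submodules $S_i/S\cong pS_i$ of $M/S$ are killed by $N/p$, and so they stabilise.
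\end{proof}

We now recall tilting. Let $(\mathcal T,\mathcal F)$ be a torsion pair in the modules over a ring $R$. Its \emph{heart} is the full subcategory of the derived category of $R$ on the complexes $C$ with $\h^0(C)\in\mathcal F$, $\h^1(C)\in\mathcal T$, and no other cohomology. It is abelian, and its short exact sequences are the exact triangles with terms in it \cite{HRS}. In particular, $\h^0$ is left exact and $\h^1$ is right exact on the heart.

\begin{thm}[\cite{PS}, {\cite[Theorem 5.2]{Sao}}]\label{thm:tilt}
If $\mathcal F$ is closed under direct limits, then the heart is a Grothendieck category. Suppose also that $R$ is coherent and that finitely presented modules have finitely generated torsion submodules. Then the heart is locally coherent, and its finitely presented objects are those with finitely presented cohomology.
\end{thm}

Let $\cH_F$ be the heart of the torsion pair formed by the negative and the positive $\Lambda$-modules. By Lemma~\ref{lem:restrict}, both parts of Theorem~\ref{thm:tilt} apply to it.

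\begin{prop}\label{prop:noeth}
Every finitely presented object of $\cH_F$ is Noetherian.
\end{prop}
\begin{proof}
For $C\in\cH_F$, the complex $\cO\otimes^{\mathbf L}_\Lambda C$ has cohomology only in degree zero. This cohomology $\rho(C)$ is thus an exact functor of $C$, and it sits in an exact sequence
\[
0\to\cO\otimes_\Lambda\h^0(C)\to\rho(C)\to\tau(\h^1(C))\to0.
\]
If $\rho(C)=0$, then $\h^1(C)$ is both positive and negative, so $C$ is an acyclic module placed in degree zero.

Let $C$ be finitely presented. It suffices to show that every chain $C_1\leqslant C_2\leqslant\cdots$ of finitely presented subobjects stabilises. As $\rho(C)$ is a finitely generated $\cO$-module, the $\rho(C_i)$ stabilise. After factoring out a term of the chain, we may assume that $\rho(C_i)=0$ for all $i$. The $C_i$ are then finitely generated acyclic submodules of $\h^0(C)$, and Lemma~\ref{lem:acc} applies.
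\end{proof}

\section{Proof of the main result}

\begin{thm}\label{thm:polyZ}
If $G$ has a free normal subgroup $F$ with $G/F$ poly-$\Z$, then $\Z[G]$ is coherent.
\end{thm}
\begin{proof}
Let $F\leqslant H\leqslant G$, and call a $\Z[H]$-module positive or negative if it is so over $\Z[F]$. These notions are invariant under automorphisms of $F$, so the largest negative $\Z[F]$-submodule of a $\Z[H]$-module is $H$-invariant. We thus obtain a torsion pair over $\Z[H]$, and its heart $\cH_H$ is a Grothendieck category by Theorem~\ref{thm:tilt}.

Over $\Z[F]$, an induced module is a direct sum of twists of the original module by automorphisms of $F$. Hence induction and restriction give adjoint exact functors between the hearts $\cH_H$. Restriction kills no non-zero object, so it is faithful.

\begin{claim}\label{claim:hilbert}
If $C\in\cH_F$ is finitely presented, then $\Ind_F^GC$ is Noetherian in $\cH_G$.
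\end{claim}
\begin{proof}
By Proposition~\ref{prop:noeth} and induction along a poly-$\Z$ series, it is enough to treat one step. So let $F\leqslant N\leqslant H=N\rtimes\langle t\rangle\leqslant G$, with $t$ of infinite order, and let $C\in\cH_N$ be Noetherian. Let $\sigma$ be the autoequivalence of $\cH_N$ given by twisting by $t$. Then $\Res\Ind_N^HC=\bigoplus_{j\in\Z}\sigma^jC$. For a subobject $Y\leqslant\Ind_N^HC$, multiplication by $t$ identifies $\sigma\Res Y$ with $\Res Y$, compatibly with the shift of summands. Put
\[
Y_n=\Res Y\cap\bigoplus_{j=0}^n\sigma^jC,
\]
and let $\ell_n(Y)\leqslant C$ be the image of $Y_n$ in the summand with $j=0$. With $Y_{-1}=0$, there are exact sequences
\[
0\to\sigma Y_{n-1}\to Y_n\to\ell_n(Y)\to0.
\]
Suppose that $Y\leqslant Y'$ and $\ell_n(Y)=\ell_n(Y')$ for all $n$. By induction, $Y_n=Y'_n$ for all $n$. In a Grothendieck category intersections commute with directed unions, so $\Res Y$ is the union of the $\sigma^{-n}Y_{2n}$, and likewise for $Y'$. Hence $Y=Y'$.

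Now let $Y^1\leqslant Y^2\leqslant\cdots$ be a chain of subobjects. The subobjects $\ell_n(Y^i)$ of $C$ increase with both $n$ and $i$. Since $C$ is Noetherian, there is a largest one, $\ell_{n_0}(Y^{i_0})$, and each of the finitely many chains with $n<n_0$ stabilises. So for large $i$, all the $\ell_n(Y^i)$ are independent of $i$, and the chain stabilises. \renewcommand\qedsymbol{$\diamond$}
\end{proof}

For every $Y\in\cH_G$, the counit $\Ind_F^G\Res Y\to Y$ is an epimorphism, as it splits after restriction. Since $\cH_F$ is generated by its finitely presented objects, every Noetherian object of $\cH_G$ is a quotient of $\Ind_F^GC$ for some finitely presented $C$. The cohomology modules of $\Ind_F^GC$ are finitely presented over $\Z[G]$. In particular, $\h^1$ of a Noetherian object is finitely generated.

Let $K$ be the kernel of a map $\Z[G]^m\to\Z[G]^n$. Both $K$ and $\Z[G]^m/K$ are submodules of free modules, so they are positive. Hence $K$ is a subobject of $\Z[G]^m=\Ind_F^G\Z[F]^m$ in $\cH_G$, and it is Noetherian by Claim~\ref{claim:hilbert}. Choose an exact sequence $0\to Y\to\Ind_F^GC\to K\to0$ in $\cH_G$, with $C$ finitely presented. By the claim again, $Y$ is Noetherian. Consider the exact sequence of modules
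\[
\h^0(\Ind_F^GC)\to K\to\h^1(Y)\to\h^1(\Ind_F^GC)\to0.
\]
The module $\h^1(Y)$ is finitely generated and $\h^1(\Ind_F^GC)$ is finitely presented, so the map between them has finitely generated kernel. As $\h^0(\Ind_F^GC)$ is finitely generated, so is $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Polycyclic groups are virtually poly-$\Z$, so (2) follows from Theorem~\ref{thm:polyZ}.

In (1), we may assume that $G$ is finitely generated, by passing to a directed union. If $G$ is torsion-free, apply Theorem~\ref{thm:onerel}. Otherwise $G$ is virtually free-by-cyclic \cite{KL2}, and (2) applies.

In (3), we may again assume that $G$ is finitely generated. By Scott's core theorem and passage to a double cover, we may take $G=\pi_1(M)$ with $M$ compact and orientable. We refer to \cite{AFW} for the standard facts used below. The group $G$ is a free product of finite groups, infinite cyclic groups, and fundamental groups of compact aspherical $3$-manifolds. By Theorem~\ref{thm:graph}, we may assume that $M$ is aspherical.

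If $\partial M\neq\emptyset$, then $\cd(G)\leqslant2$, so $G$ is virtually free-by-cyclic \cite[Theorem 1.1]{KL1} and (2) applies. Let $M$ be closed. By geometrisation, either $M$ is hyperbolic or a finite cover of $M$ contains an embedded incompressible torus. In the second case, cutting along the torus splits a finite-index subgroup of $G$ over $\Z^2$, with vertex groups of the kind just treated, and Theorem~\ref{thm:graph} applies.

In the hyperbolic case, Agol's theorem \cite{Ago} gives a finite cover $M'$ that fibres over the circle and has $b_1(M')\geqslant2$. The fibration class and an independent integral class define a map $\pi_1(M')\to\Z^2$. Its kernel has infinite index in the fundamental group of the fibre surface, and is therefore free. So (2) applies once more.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim2}]
In (1), the group $G$ is free-by-\{poly-$\Z$\} by \cite[Corollary 1.2]{FS}, so Theorem~\ref{thm:polyZ} applies. In (2), it is proved in \cite{FLS} that the following are equivalent: $G$ is coherent; $\Q[G]$ is coherent; $\bt(G)=0$; $G$ is virtually free-by-cyclic. The last condition implies that $\Z[G]$ is coherent by Theorem~\ref{thm:main}, and coherence of $\Z[G]$ passes to its central localisation $\Q[G]$.
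\end{proof}

\end{document}
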